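# No dichotomy for H-colouring of planar and bounded-degree graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every problem in NP is polynomial-time equivalent to $H$-colouring of planar graphs, for some finite undirected graph $H$. The same holds for graphs of maximum degree at most $\Delta$, for each $\Delta\ge3$. Hence, unless P = NP, the dichotomy theorems for graphs, signed graphs and constraint satisfaction problems all fail on these inputs. More generally, if P ≠ NP, a class closed under topological minors has a dichotomy for $H$-colouring exactly when it has bounded treewidth or contains all graphs.

## 1. Introduction

For a finite graph $H$ and a graph class $\mathcal C$, let $\mathrm{Hom}_{\mathcal C}(H)$ be the problem of deciding whether a given $G\in\mathcal C$ has a homomorphism to $H$, written $G\to H$.

On unrestricted inputs this problem is in P or NP-complete, by the theorem of Hell and Nešetřil [12]. Bulatov [4] and Zhuk [23] extended this to all finite-domain constraint satisfaction problems (CSPs). Brewster, Foucaud, Hell and Naserasr [2] found the explicit dichotomy for a large class of signed graphs, and Brewster and Siggers [3] completed it. The paper [2] ends by proposing the study of planar and bounded-degree inputs.

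**Previous results.** For planar inputs, NP-completeness is known for particular families of targets, including odd cycles, squares of cycles of length at least six, and unbalanced even signed cycles [5, 17]. Dross et al. [5] record that no planar dichotomy is known, even for unsigned graphs. Planar dichotomies do hold for Boolean CSPs [6, 13] and for counting homomorphisms to arbitrary nonnegatively weighted targets [16].

For bounded degree, see [8]. Siggers [22] proved that $H$-colouring, for non-bipartite $H$, is NP-complete once the degree bound is large enough in terms of $H$. This leaves fixed degree bounds open. Guzmán-Pro and Martin [10] asked whether the CSP dichotomy survives when one digraph is forbidden as a subgraph, or as an induced subgraph.

Several formalisms more expressive than finite-target homomorphism problems are known to capture all of NP [7, 14]. We show that ordinary $H$-colouring does so on sparse inputs.

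**New results.** Call $\mathrm{Hom}_{\mathcal C}(H)$ *equivalent* to $L\subseteq\{0,1\}^*$ if there are polynomial-time algorithms for both of the following tasks.

1. Given a word $\omega$, construct $G\in\mathcal C$ such that $G\to H$ if and only if $\omega\in L$.
2. Given $G\in\mathcal C$, either correctly report $G\not\to H$, or list words such that $G\to H$ if and only if all of them belong to $L$.

Membership of the input in $\mathcal C$ is treated as a promise. For minor-closed classes and for degree bounds it can be checked in polynomial time.

**Theorem 1.1.** *Let $\mathcal C$ be a graph class that is closed under topological minors, has unbounded treewidth, and is not the class of all graphs. For every $L\in\mathrm{NP}$ there is a finite simple graph $H$ such that $\mathrm{Hom}_{\mathcal C}(H)$ is equivalent to $L$. For fixed $\mathcal C$, one can compute $H$ from a nondeterministic machine for $L$ and its polynomial time bound.*

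Examples of such classes are planar graphs, planar subcubic graphs, graphs on a fixed surface, $K_t$-minor-free graphs for $t\ge5$, and graphs of maximum degree at most $\Delta$ for $\Delta\ge3$.

On classes of bounded treewidth, $H$-colouring is in P by dynamic programming. So Theorem 1.1, Ladner's theorem [15] and [12] give a complete classification.

**Corollary 1.2.** *Assume $\mathrm P\ne\mathrm{NP}$, and let $\mathcal C$ be closed under topological minors. Every problem $\mathrm{Hom}_{\mathcal C}(H)$ is in P or NP-complete if and only if $\mathcal C$ has bounded treewidth or is the class of all graphs.*

Section 7 transfers the theorem to signed graphs and shows that tractability is undecidable unless P = NP. It also answers both general questions of Guzmán-Pro and Martin negatively, under the same assumption.

**Method.** Local rules can simulate a computation on a rectangular grid. The obstacle is that an input may cut and reglue grids, and so use the same rules to encode an NP-hard problem. We prevent this in two steps.

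- A parity rule lets the colouring switch off the computation on every defective grid, but never on a perfect rectangle (Section 3).
- Homomorphisms cannot certify that two vertices are different, so the parity rule cannot detect a grid that branches. We show that in $\mathcal C$ large grid patches essentially cannot branch (Section 5).

The parity rule is a Tseitin-type constraint, and certifying a defect in a grid is an idea also used in distributed computing [1]. Oblivious machines are used as in Feder and Vardi [7]. Building clique minors from crossings in a grid is a technique of Robertson and Seymour [21].

All graphs are simple. They are finite, except for the periodic graphs of Section 4.

## 2. Preliminaries

Fix $\mathcal C$ as in Theorem 1.1. One of two cases holds.

- **Case I.** $\mathcal C$ contains all planar subcubic graphs, and for some $t\ge2$ no member of $\mathcal C$ has a $K_t$ minor.
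- **Case II.** For some $\Delta\ge3$, $\mathcal C$ contains all graphs of maximum degree at most $\Delta$ and omits a graph $F$ of maximum degree $\Delta+1$.

Indeed, if $\mathcal C$ contains all subcubic graphs, take $\Delta$ as large as possible. Otherwise $\mathcal C$ omits a subcubic graph. A subcubic minor is always a topological minor, so $\mathcal C$ excludes this graph as a minor. The same fact and the grid theorem [20] show that $\mathcal C$ contains every planar subcubic graph.

An *elimination forest* of a graph is a rooted forest on its vertex set such that every edge of the graph joins an ancestor to a descendant. Roots have depth 1. Every connected subgraph has a unique vertex of least depth, and this vertex is an ancestor of all its other vertices.

Classes excluding a topological minor have bounded expansion, and therefore have low tree-depth colourings.

**Fact 2.1** (Nešetřil and Ossona de Mendez [19]). *For every $d$ there is $N$ such that each $G\in\mathcal C$ has a proper colouring $c:V(G)\to[N]$ with the following property. For every set $I$ of at most $d$ colours, the graph $G_I=G[c^{-1}(I)]$ has an elimination forest of depth at most $d$.*

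Let $\Lambda$ be a finite set and $\mathcal F$ a set of graphs with vertex labels in $\Lambda$. A labelled graph *avoids* $\mathcal F$ if no member of $\mathcal F$ has a label-preserving homomorphism to it. The next lemma is due to Madelaine [18], extending work of Häggkvist and Hell [11] and of Nešetřil and Ossona de Mendez. We include the proof because we need effectivity.

**Lemma 2.2.** *Let $\mathcal F$ be a set of connected $\Lambda$-labelled graphs with at most $d$ vertices each. There is a graph $H$ such that $G\in\mathcal C$ maps to $H$ if and only if some labelling of $G$ avoids $\mathcal F$. For fixed $d$, the graph $H$ is computable from $\Lambda$ and $\mathcal F$.*

*Proof.* Consider a labelled graph with an elimination forest of depth at most $d$. Decorate each vertex with its label and the set of depths of the ancestors adjacent to it. If two sibling subtrees, or two whole trees, are isomorphic with their decorations, fold one onto the other. Repeating this maps the labelled graph onto a subgraph of itself. By induction on depth, the order of this subgraph is at most a computable number $b=b(d,|\Lambda|)$.

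Let $U$ be the disjoint union of all labelled graphs of order at most $b$ that avoid $\mathcal F$, up to isomorphism. Since the members of $\mathcal F$ are connected, $U$ avoids $\mathcal F$. Take $N$ from Fact 2.1.

The vertices of $H$ are the tuples $(\ell,i,(u_I)_I)$. Here $\ell\in\Lambda$ and $i\in[N]$, the index $I$ ranges over the sets of at most $d$ colours containing $i$, and each $u_I$ is a vertex of $U$ labelled $\ell$. Two tuples are adjacent if $i\ne i'$ and $u_Iu'_I\in E(U)$ for all $I$ containing both $i$ and $i'$.

Label $H$ by the first coordinate. The image of a member of $\mathcal F$ in $H$ would use a set $I$ of at most $d$ colours, and projecting to $u_I$ would map it to $U$. So $H$ avoids $\mathcal F$, and any homomorphism $G\to H$ pulls back a labelling that avoids $\mathcal F$.

Conversely, suppose a labelling $\lambda$ of $G\in\mathcal C$ avoids $\mathcal F$. Folding gives label-preserving homomorphisms $f_I:G_I\to U$. Then $v\mapsto(\lambda(v),c(v),(f_I(v))_I)$ is a homomorphism to $H$. ∎

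## 3. Rules that compute only on perfect rectangles

A *type* consists of a letter from $\{0,1,\#\}$ and a subset of the four flags *left, right, bottom, top*. A *grid system* is a finite set of typed points with two partial injections $R$ and $U$, subject to the following *flag conditions*.

- If $y=Rx$, then $x$ lacks the flag right, $y$ lacks the flag left, and they agree on the flags bottom and top.
- If $y=Ux$, then $x$ lacks the flag top, $y$ lacks the flag bottom, and they agree on the flags left and right.

The pairs $(x,Rx)$ and $(x,Ux)$ are *arcs*. Connectivity refers to these arcs, ignoring their directions.

A *rectangle* is a grid system isomorphic to a nonempty box in $\mathbb Z^2$, with $R$ and $U$ the unit steps, the flags marking exactly the four sides, and arbitrary letters. Its *word* is the longest prefix of its bottom row that contains no $\#$.

An *origin* is a point with the flags left and bottom. A point $x$ is *complete* if:

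- it has a neighbour in each direction for which it has no flag; and
- if it lacks both right and top, then $URx$ and $RUx$ are defined and equal.

**Lemma 3.1.** *A connected grid system that has an origin and only complete points is a rectangle.*

*Proof.* An origin $o$ has no $R$-preimage. So $o,Ro,R^2o,\dots$ has no repetition and terminates. Call this path the first row. Exactly its first point has the flag left, exactly its last point has the flag right, and all its points have the flag bottom.

The points of a row agree on the flag top. If they lack it, completeness shows that $U$ maps the row onto another $R$-path with the same left and right flags. Call this the next row. The process stops because $o,Uo,U^2o,\dots$ has no repetition.

The rows are maximal $R$-paths with distinct first points, so they are disjoint. Injectivity and the flags show that no further arc meets them. ∎

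A *rule set* consists of a finite set $Q$ and finitely many *forbidden configurations*, which are connected grid systems with a value in $Q$ at each point. A valuation $X\to Q$ of a grid system $X$ is *valid* if no forbidden configuration maps to $X$ preserving types, values and both kinds of arcs. These maps need not be injective.

**Proposition 3.2.** *For every $L\in\mathrm{NP}$ there are a rule set, with configurations of at most six points, and functions $a(n)>n$ and $b(n)\ge1$ with the following properties. The functions are polynomially bounded and computable in time polynomial in $n$. A grid system has no valid valuation if and only if one of its components is a rectangle with word $\omega\notin L$, width at least $a(|\omega|)$ and height at least $b(|\omega|)$.*

*Proof.* **The machine.** Take a nondeterministic machine for $L$ with a single one-way infinite tape, and make it oblivious in the standard way. It marks off a work area of polynomial length and simulates one original step in each of a prescribed polynomial number of full sweeps. It announces its verdict in a final step, without moving the head. All runs on inputs of length $n$ then take exactly $b(n)$ steps and visit exactly $a(n)>n$ cells.

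**The tiles.** Use the usual tiles for space-time diagrams. A tile records one cell before and after one step, including the state if the head is present. For each vertical side it also records whether the head crosses it, in which direction and in which state. Adjacent tiles must agree on their common side.

The type of a point restricts its tile so that no head enters from outside and the bottom row starts from the initial configuration on the word of the rectangle. One extra bit along that row records whether a $\#$ has occurred. Tiles that reject are omitted, and an accepting state persists. The head may leave through the right side, after which the tape is copied unchanged.

Consider a rectangle with word $\omega$. If its width is less than $a(|\omega|)$ or its height is less than $b(|\omega|)$, the simulation ends before the verdict, so the rectangle can be tiled. Otherwise it can be tiled if and only if $\omega\in L$.

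**The rules.** The value of a point consists of a mode (*on* or *off*), a tile, and two bits, assigned to its outgoing $R$-arc and $U$-arc when these exist. We impose three rules.

1. The two ends of every arc have the same mode.
2. Points that are on obey the tiling conditions.
3. If a complete point is off, the sum modulo 2 of the bits on its incident arcs is 1 if it is an origin and 0 otherwise. Loops count twice.

A violation of rule 1 or 2 is witnessed by a point or an arc. A violation of rule 3, including the completeness of the point, is witnessed by the point, its neighbours and, when required, the fourth corner of its square. So these conditions form a rule set of the stated size.

A component with no origin can be switched off, with all bits zero. A component with an incomplete point $y$ can also be switched off: choose a path from each origin to $y$ and add these paths modulo 2.

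By Lemma 3.1, every other component is a rectangle. All points of a rectangle are complete and exactly one is an origin. If it were off, summing the equations of rule 3 would give $0=1$. Hence a rectangle has a valid valuation exactly when it can be tiled. ∎

## 4. Finding grids in graphs

Nothing in this section depends on $L$.

In Case I put $q=5\binom t2(t+3)$. In Case II let $F'$ be obtained from $F$ by subdividing every edge twice, and put $q=20|V(F')|$. In both cases put
$$K=q^2,\qquad h=2^{5K},\qquad O=[-h,h]^2\cap\mathbb Z^2,\qquad W=[-2h,2h]^2\cap\mathbb Z^2 .$$

### The periodic graph

We define a graph $\Gamma$ on $\mathbb Z^2\times Y$, with $Y$ finite, that is invariant under translations. The set $\{p\}\times Y$ is the *fibre* over $p$. Let $e_1,e_2$ be the unit vectors.

Start with the *wall*. Over each $p$ take the tree on the vertices $\mathsf w,\mathsf s,\mathsf a,\mathsf m,\mathsf b,\mathsf e,\mathsf n$ with edges
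$$\mathsf{wa},\ \mathsf{sa},\ \mathsf{am},\ \mathsf{mb},\ \mathsf{be},\ \mathsf{bn}.$$
Join $(p,\mathsf e)$ to $(p+e_1,\mathsf w)$, and $(p,\mathsf n)$ to $(p+e_2,\mathsf s)$. The wall is a bipartite subdivision of the hexagonal lattice, of girth 16. In Case I, $\Gamma$ is the wall.

In Case II, attach $\Delta-\deg(v)$ pendant paths, called *tails*, to each wall vertex $v$. They belong to the fibre of $v$. The neighbour of $v$ on a tail is the *port* of that tail. Two distinct tails are *partners* if their fibres differ by at most $4h$ in each coordinate.

Every tail has the same number $D$ of partners. Give it length $3D$, and assign its vertices at distances $3,6,\dots,3D$ from the wall bijectively to its partners. For each pair of partners, join the two assigned vertices by a new path, called a *link*. Its length is 13 or 14, whichever keeps the graph bipartite. Put its interior in the fibre of one of the two tails. Make all these choices invariant under translation.

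In Case II every vertex of degree 2 in the wall has a tail, and no two vertices of degree 3 in the wall are adjacent. Hence:

**(P)** In Case II, every edge $vu$ with $v$ in the wall extends to a path $vu\cdots$ of length at most 3 that ends at a port and otherwise lies in the wall.

In both cases $\Gamma$ has the following properties.

- **(F1)** It is bipartite, with girth greater than 12. It is planar and subcubic in Case I, and has maximum degree $\Delta$ in Case II.
- **(F2)** Each fibre is connected, and fibres over adjacent points of $\mathbb Z^2$ are joined by an edge.
- **(F3)** Every vertex lies on a path of length between 1 and 6 whose ends have degree 2.

For wall vertices in Case II, (F3) follows by applying (P) to two incident edges. In all other cases it is immediate.

### Markers

We use odd subdivisions of $K_4$, familiar from [9].

**Lemma 4.1.** *For every $k$ there are connected planar subcubic graphs $T_1,\dots,T_k$, each with a root of degree 2, with the following property. Let $B^+$ be obtained from a bipartite graph $B$ by adding disjoint copies of these graphs, each joined to $B$ by one edge at its root. Then every homomorphism $T_i\to B^+$ has its image in an added copy of $T_i$.*

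*Proof.* Put $\gamma=2k+3$ and $(a,b,c)=(1,i,\gamma-1-i)$. Obtain $T_i$ from $K_4$ by replacing its three pairs of opposite edges with paths, called threads, of lengths $a$, $b$ and $c$. Choose any vertex of degree 2 as the root. These graphs are 2-connected and pairwise non-isomorphic. Each has $2\gamma-2$ vertices and $2\gamma$ edges, and all its odd cycles have length $\gamma$. So $B^+$ has no odd closed walk shorter than $\gamma$.

We claim that any two distinct vertices of $T_i$ are joined by an odd walk shorter than $\gamma$. This is clear if they lie on a common $\gamma$-cycle. Otherwise they are interior to opposite threads, say of length $c$; the other two cases are the same. If their positions along these threads are $x$ and $y$, they are joined by walks of lengths
$$x+a+y,\quad (c-x)+a+(c-y);\qquad x+b+(c-y),\quad (c-x)+b+y .$$
Since $a+b+c$ is odd, one of these two pairs consists of odd numbers. The pairs have averages $a+c$ and $b+c$, both less than $\gamma$. This proves the claim.

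Consequently every homomorphism $T_i\to B^+$ is injective. Its image is 2-connected and non-bipartite, so it lies in an added copy of some $T_j$. Counting vertices and edges shows that the map is an isomorphism onto that copy, so $j=i$. ∎

### Roles and windows

Choose $M>4h$ so large that distinct vertices of $\Gamma$ differing by a translation in $M\mathbb Z^2$ are at distance greater than 12. A *role* is an element of $\mathbb Z_M^2\times Y$. Write $\bar v$ for the reduction of $v\in V(\Gamma)$ modulo $M$.

Apply Lemma 4.1 to get one marker $T_{\rho,\tau}$ for each role $\rho$ and each $\tau$ that is either a type or the symbol "blank". In any graph $G$, a *$(\rho,\tau)$-anchor* is the image of the root under a homomorphism $T_{\rho,\tau}\to G$.

For each role $\rho$, fix a path $v_0\cdots v_\ell$ as in (F3) and an index $j$ with $\bar v_j=\rho$. A vertex $z$ of $G$ *has role $\rho$* if $G$ contains a walk
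$$z_{-1}z_0\cdots z_\ell z_{\ell+1}$$
such that $z_j=z$, the vertex $z_{-1}$ is a $(\bar v_0,\tau)$-anchor, and $z_{\ell+1}$ is a $(\bar v_\ell,\tau')$-anchor, for some $\tau,\tau'$.

Let $\Gamma_W=\Gamma[W\times Y]$, a finite connected graph. For a type $\tau$, a *window of type $\tau$* in $G$ is a homomorphism $f:\Gamma_W\to G$ such that:

- for some *offset* $\pi\in\mathbb Z_M^2$, every $f(p,y)$ has role $(\pi+p,y)$; and
- $f(0,\mathsf m)$ is adjacent to a $(\rho,\tau)$-anchor for some $\rho$.

Two windows *meet at* $p\in W$ if they agree on some wall vertex over $p$. For windows $f,g$ we write:

- $f\sim g$ if they meet at $K$ or more points of $O$;
- $f\to_i g$ if $g(p,y)=f(p+e_i,y)$ whenever $p,p+e_i\in W$ and $y\in Y$.

Call $G$ *admissible* if no vertex has two different roles and no windows $f\sim g$ have different types. Taking $f=g$ shows that each window in an admissible graph has a unique type.

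**Lemma 4.2.** *Given a rectangle $P\subseteq\mathbb Z^2$, one can construct in polynomial time an admissible graph $G_P\in\mathcal C$ whose windows are indexed by $P$, with the following properties. The window $f_p$ has the type of $p$; we have $f_p\sim f_{p'}$ exactly when $p=p'$; and $f_p\to_i f_{p'}$ exactly when $p'=p+e_i$.*

*Proof.* Let $B$ be the subgraph of $\Gamma$ induced by the vertices within distance 6 of $(P+W)\times Y$. To each vertex $v=(p,y)$ of $B$ that has degree 2 in $\Gamma$, attach a copy of $T_{\bar v,\tau}$ by an edge to its root. Here $\tau$ is the type of $p$ if $p\in P$, and is blank otherwise. The resulting graph $G_P$ lies in $\mathcal C$ by (F1).

Consider a walk witnessing a role $\rho$, with fixed path $v_0\cdots v_\ell$. By Lemma 4.1, it runs from the marker at a vertex $x$ with $\bar x=\bar v_0$ to the marker at a vertex $x'$ with $\bar x'=\bar v_\ell$. These markers are different because $\bar v_0\ne\bar v_\ell$. The walk uses both attaching edges, so it contains an $x$–$x'$ path in $B$ of length at most $\ell$.

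Translate the fixed path by an element of $M\mathbb Z^2$ so that $v_0=x$. Then $x'$ and $v_\ell$ are at distance at most 12, so they are equal. By the girth bound, the walk consists exactly of the fixed path and the two attaching edges. Thus marker vertices have no role, and a vertex $v\in B$ has no role other than $\bar v$. By the choice of $B$, every $v\in(P+W)\times Y$ does have role $\bar v$.

Distinct neighbours of a vertex of $\Gamma$ have distinct reductions, and $\Gamma_W$ is connected. Hence every window is a translation $f_p:(p',y)\mapsto(p'+p,y)$. The type requirement forces $p\in P$ and gives $f_p$ the type of $p$. Conversely, each such $f_p$ is a window. Distinct translations agree nowhere, which gives the remaining assertions. ∎

## 5. Large patches cannot branch

Throughout this section, $G\in\mathcal C$ is admissible. Since roles are unique and $M>4h$, we have:

**(∗)** Windows that meet have the same offset. If $f,g$ have the same offset and $f(u)=g(v)$, then $u=v$. In particular, windows are injective.

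**Lemma 5.1.** *Let $f_0,f_1,f_2$ be windows. Call a row or column of $O$ bad if it contains a point where $f_0,f_1$ meet, a point where $f_1,f_2$ meet, and a point where $f_0,f_2$ do not meet. There are fewer than $q$ bad columns and fewer than $q$ bad rows.*

*Proof.* Suppose there are $q$ bad columns; the argument for rows is the same. By (∗), the three windows have the same offset.

**Case I.** We construct a $K_t$ minor. For $p\in W$ put $S_j(p)=f_j(\{p\}\times Y)$, and call $j$ the *sheet*. By (F2) and (∗):

- each $S_j(p)$ is connected;
- sets on the same sheet over adjacent points are joined by an edge;
- sets over different points are disjoint;
- $S_i(p)$ and $S_j(p)$ intersect exactly when $f_i,f_j$ meet at $p$.

Choose $5\binom t2$ bad columns at mutual distances at least $t+3$. Each of them, with its two neighbouring columns, forms a *block* of $W$. We draw $t$ paths, called *strands*, from left to right in the square grid on $W$. They will reverse their vertical order by $\binom t2$ exchanges of consecutive strands, so that every pair is exchanged once.

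An exchange of a strand $A$ with the strand $A'$ just above it uses five consecutive blocks. In their middle columns choose points $p_1,\dots,p_5\in O$ such that $f_0,f_1$ meet at $p_1$ and $p_5$, the windows $f_1,f_2$ meet at $p_2$ and $p_4$, and $f_0,f_2$ do not meet at $p_3$.

In blocks 1, 2, 4 and 5, the strands run horizontally in $t$ consecutive rows, with $A$ passing through the chosen point. In block 3, write $p_3=(x,y)$. The strand $A$ runs horizontally through $p_3$, while $A'$ follows
$$(x-1,y+1),\ (x,y+1),\ (x,y),\ (x,y-1),\ (x+1,y-1).$$
The other strands run horizontally in the nearest free rows above and below. Everything fits in $W$ because $h\ge t$.

Between consecutive blocks lies a subgrid with at least $t$ columns. Any $t$ points on its left side can be linked to any $t$ points on its right side by disjoint paths. Indeed, a set of fewer than $t$ vertices misses a column, the row of a left terminal and the row of a right terminal, so Menger's theorem applies. By planarity the paths preserve vertical order. This completes the strands, which intersect only at the points $p_3$ of the exchanges.

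In each exchange, put $A$ on sheet 1 from $p_1$ to $p_2$, on sheet 2 from $p_2$ to $p_4$, and on sheet 1 from $p_4$ to $p_5$. Put everything else on sheet 0. Where a strand changes sheet, it is on both sheets.

Replace each strand by the union of the corresponding sets $S_j(p)$. These $t$ sets are connected, because sheets change only where they meet. They are disjoint, because $S_2(p_3)\cap S_0(p_3)=\emptyset$. Any two are adjacent, because the two strands enter the first block of their exchange in consecutive rows on sheet 0. This is a $K_t$ minor of $G$, a contradiction.

**Case II.** We construct a subdivision of $F'$. Since the edges of $F$ were subdivided twice, $F'$ has a matching covering all its vertices of degree $\Delta+1$. Fix such a matching, and put $k=|V(F')|$.

In each bad column, one of the pairs $(f_0,f_1)$ and $(f_1,f_2)$ agrees on some wall vertex and disagrees on another. One pair, say $(f,g)$, does so in at least $10k$ columns. The wall over a column of $O$ is connected, so each of these columns contains a wall edge $vu$ with
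$$f(v)=g(v),\qquad f(u)\ne g(u).$$
Choose $k$ such edges in columns at mutual distances at least 10.

For each chosen edge, use (P) to build $\Delta+1$ paths from $v$ to ports, called *legs*. Take one through each of the $\Delta-1$ neighbours of $v$ other than $u$. Take two more that begin with $vu$ and continue through different neighbours of $u$ other than $v$.

All legs have length at most 4. By the girth bound, the legs at $v$ share only $v$, except that the last two also share $u$. Legs belonging to different chosen edges are disjoint. Call the last leg the *$g$-leg* and the other $\Delta$ legs the *$f$-legs*.

Identify $V(F')$ with the $k$ chosen vertices $v$. At each vertex, assign distinct legs to its incident edges: the $g$-leg to its matching edge, if it has one, and $f$-legs to the others. For each edge of $F'$, join its two legs along their tails and the link between those tails. This link exists and lies in $\Gamma_W$, because both tails lie over $W$. Map the resulting path into $G$ by $g$ if the edge is in the matching, and by $f$ otherwise.

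Different paths use different tails and links. Apart from their ends, two paths can therefore share only vertices $u$ of chosen edges. In that event one is mapped by $f$ and the other by $g$, and $f(u)\ne g(u)$. By (∗), the images are internally disjoint paths. Since $f(v)=g(v)$ at every branch vertex, they form a subdivision of $F'$, and hence of $F$. This contradicts $F\notin\mathcal C$. ∎

**Lemma 5.2.**

1. *If $f\sim g$, then $f,g$ fail to meet at fewer than $K$ points of $O$.*
2. *The relation $\sim$ is an equivalence relation.*
3. *If $f\to_i f'$ and $g\to_i g'$, then $f\sim g$ if and only if $f'\sim g'$.*

*Proof.* (1) Call a row or column of $O$ *mixed* if it contains both a meeting point and a non-meeting point of $f,g$. Lemma 5.1, applied to $f,g,g$, gives fewer than $q$ mixed rows and fewer than $q$ mixed columns. So unmixed rows and unmixed columns both exist. Each unmixed row crosses each unmixed column, so all their points are of one kind. Every point of the other kind lies in a mixed row and a mixed column, so there are fewer than $q^2=K$ such points. As $f\sim g$, these are the non-meeting points.

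(2) Reflexivity and symmetry are clear. Suppose $f_0\sim f_1\sim f_2$ but $f_0\not\sim f_2$. By (1), at all but fewer than $3K$ points of $O$, the pairs $f_0,f_1$ and $f_1,f_2$ meet while $f_0,f_2$ do not. Then at least $2h+1-3K\ge q$ columns are bad, a contradiction.

(3) If $p,p+e_i\in O$, then $f',g'$ meet at $p$ exactly when $f,g$ meet at $p+e_i$. There are $2h(2h+1)\ge2K$ such points $p$. Now apply (1) in either direction. ∎

We can now associate a grid system $X(G)$ with $G$. Its points are the classes $[f]$ of windows, with their types. Put $R[f]=[g]$ when $f\to_1g$ and the two types satisfy the flag condition for $R$. Define $U$ in the same way from $\to_2$. By Lemma 5.2(3), these are well-defined partial injections.

The markers and $\Gamma_W$ are fixed finite graphs. So admissibility can be tested, and $X(G)$ computed, in polynomial time. Lemma 4.2 gives
$$X(G_P)\cong P. \tag{1}$$

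A vertex of $G$ may lie in windows from arbitrarily many classes. Nevertheless, a bounded set of vertex labels can store an independent value for every class.

**Lemma 5.3.** *For every finite nonempty set $Q$ there are a finite set $\Lambda$ and a map $\mathrm{dec}:\Lambda^{V(\Gamma_W)}\to Q$, computable from $Q$, with the following property. For every admissible $G\in\mathcal C$ and every $\varphi:X(G)\to Q$, there is a labelling $\lambda:V(G)\to\Lambda$ such that*
$$\mathrm{dec}(\lambda\circ f)=\varphi([f])\quad\text{for every window }f.$$

*Proof.* Fix a path $J$ with $h=2^{5K}$ vertices in the wall over a row of $O$, running through vertices $\mathsf w,\mathsf a,\mathsf m,\mathsf b,\mathsf e$. It has at most five vertices in each fibre.

Apply Fact 2.1 with $d=h$, and fix an elimination forest of depth at most $h$ for each $G_I$. The first part of the label of a vertex records its colour and its depth in each of these forests that contains it.

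Given a window $f$, let $I$ be the set of colours on the path $f(J)$, and measure depths in the forest of $G_I$. Put $J_1=J$. Let $u_i\in J_i$ be the vertex whose image has least depth, and let $J_{i+1}$ be a largest component of $J_i-u_i$, taking the left one in a tie. Since $|J_i|\ge2^{5K-i+1}$, this defines distinct vertices $u_1,\dots,u_{5K}$. Each $f(u_i)$ is an ancestor of, or equal to, the vertex $z_f=f(u_{5K})$.

Define the *address* of $f$ to be
$$\alpha_f=\bigl(I,\ (u_i,\operatorname{depth}f(u_i))_{i\le5K}\bigr).$$
Addresses come from a finite set that does not depend on $G$. The address of $f$ is determined by the first parts of the labels along $f(J)$.

A vertex has at most one ancestor at each depth. So if $z_f=z_g$ and $\alpha_f=\alpha_g$, then $f(u_i)=g(u_i)$ for all $i$. The vertices $u_i$ lie in at least $K$ fibres, and therefore $f\sim g$.

Let the second part of each label be a table from addresses to $Q$. By the previous paragraph, we can consistently store $\varphi([f])$ at the vertex $z_f$ under the address $\alpha_f$, for all $f$. Fill the other entries arbitrarily. The map $\mathrm{dec}$ computes the address from the first parts and reads the table at $u_{5K}$. On labellings where this procedure is undefined, it returns a fixed value. ∎

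## 6. Proof of Theorem 1.1

Given $L$, take the rule set of Proposition 3.2, and then $\Lambda$ and $\mathrm{dec}$ from Lemma 5.3. In a graph labelled by $\lambda$, call $\mathrm{dec}(\lambda\circ f)$ the *value* of the window $f$. We forbid three events.

- **(a)** Some vertex has two different roles.
- **(b)** Some windows $f\sim g$ have different types or different values.
- **(c)** For some forbidden configuration $Z$, there are windows $f_x$ ($x\in Z$), each with the type and value of $x$, that realise all arcs of $Z$. An $R$-arc $(x,y)$ is realised if there are windows $f,g$ with $f_x\sim f\to_1g\sim f_y$. A $U$-arc is realised in the same way with $\to_2$.

We check that these events are described by finitely many connected labelled graphs. A role is witnessed by a homomorphism from a path with a marker at each end. A window of a given type is witnessed by a homomorphism from $\Gamma_W$ with such paths attached, together with one more marker for its type. There are finitely many possible witness graphs, and all are connected.

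Each of $f\sim g$ and $f\to_i g$ is a finite disjunction of nonempty sets of equalities between vertices of the two windows. For each choice of disjuncts, impose the equalities by identifying vertices of the witness graphs. For (a), identify the distinguished vertices of two role witnesses. The resulting graphs are connected; in (c) this uses the connectivity of $Z$. Discard those with loops, and list all labellings of the others that give the required values.

This yields a finite family $\mathcal F$ such that a labelled graph avoids $\mathcal F$ exactly when none of (a)–(c) occurs. Let $H$ be the graph given by Lemma 2.2. Since $|Z|\le6$, the orders of the members of $\mathcal F$ are bounded independently of $L$. So $H$ is computable from the machine for $L$ and its time bound.

We claim that, for every $G\in\mathcal C$,
$$G\to H\iff G\text{ is admissible and }X(G)\text{ has a valid valuation.} \tag{2}$$
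Suppose a labelling of $G$ avoids $\mathcal F$. The absence of (a) and (b) makes $G$ admissible and defines a valuation of $X(G)$. The absence of (c) makes this valuation valid. Conversely, if $G$ is admissible, Lemma 5.3 turns a valid valuation into a labelling in which none of the events occurs. This proves (2).

Given a word $\omega$, form the rectangle $P$ of width $a(|\omega|)$ and height $b(|\omega|)$ whose bottom row begins with $\omega$ and whose other letters are all $\#$. By (1), (2) and Proposition 3.2, $G_P\to H$ if and only if $\omega\in L$.

Given $G\in\mathcal C$, report $G\not\to H$ if $G$ is not admissible. Otherwise compute $X(G)$ and find the components that are rectangles, using Lemma 3.1. List the words $\omega$ of those with width at least $a(|\omega|)$ and height at least $b(|\omega|)$. By (2) and Proposition 3.2, $G\to H$ if and only if all listed words belong to $L$.

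Both reductions run in polynomial time. ∎

## 7. Consequences

In the first two corollaries, $\mathcal C$ is any class as in Theorem 1.1.

**Corollary 7.1 (signed graphs).** *Every language in NP is equivalent to a homomorphism problem with a fixed signed target, restricted to signed graphs whose underlying graph lies in $\mathcal C$. This holds both for sign-preserving homomorphisms and for homomorphisms with switching.*

*Proof.* Give all edges of $H$ the positive sign. A signed graph maps to this target exactly when its underlying graph maps to $H$ and it is all-positive (without switching) or balanced (with switching). Both conditions on the signs are testable in polynomial time [2]. For the reduction from $L$, make $G_P$ all-positive. ∎

**Corollary 7.2 (undecidability).**

1. *If $\mathrm P\ne\mathrm{NP}$, it is undecidable, given $H$, whether $\mathrm{Hom}_{\mathcal C}(H)$ is in P.*
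2. *Unconditionally, there is a fixed graph $H_0$ such that it is undecidable, given $H$, whether the same members of $\mathcal C$ map to $H$ and to $H_0$.*

*Proof.* Let $\mathcal M$ be a Turing machine started on the empty tape.

For (1), apply Theorem 1.1 to the set of satisfiable formulas $\psi$ such that $\mathcal M$ halts within $|\psi|$ steps. This set is NP-complete if $\mathcal M$ halts, and empty otherwise.

For (2), let $H_0$ be the target constructed for $\{0,1\}^*$. A member of $\mathcal C$ maps to $H_0$ exactly when it is admissible. Let $H$ be the target for the set of words $\omega$ such that $\mathcal M$ does not halt within $|\omega|$ steps. Admissibility does not depend on the language. So, by Section 6, the two targets accept the same members of $\mathcal C$ if and only if $\mathcal M$ never halts. ∎

The last corollary answers the two general questions in [10]. It does not address the special case of forbidden directed paths studied there.

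**Corollary 7.3.** *Assume $\mathrm P\ne\mathrm{NP}$, and let $S$ be the star with three arcs directed away from its centre. There is a finite digraph whose CSP is NP-intermediate both on digraphs with no subgraph $S$ and on digraphs with no induced $S$.*

*Proof.* Choose $H$ so that $H$-colouring is NP-intermediate on graphs of maximum degree at most 4.

Define a digraph $H_1$ on the triples $(i,A,x)$ with $i\in[41]$, $A\subseteq[41]$ and $x\in V(H)$. Put an arc from $(i,A,x)$ to $(i',A',x')$ when
$$i\ne i',\qquad i'\in A,\qquad\text{and}\qquad i\in A'\Rightarrow xx'\in E(H).$$
A loopless digraph of out-degree at most 4 maps to $H_1$ if and only if the undirected graph formed by its directed 2-cycles maps to $H$. The forward implication is immediate. For the converse, each vertex reaches at most 20 others in at most two steps. By degeneracy, we can colour with 41 colours so that each vertex differs from all of these. Take $i$ to be the colour of a vertex, $A$ the set of colours of its out-neighbours, and $x$ its image in $H$. Then $i\in A'$ holds along an arc only if the reverse arc is present, so this is a homomorphism.

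For a digraph $D$, let $D^{(2)}$ have an arc $uv$ whenever $D$ has a directed walk of length two from $u$ to $v$. Define $H_2$ on the pairs $(y,B)$ with $y\in V(H_1)$ and $B\subseteq V(H_1)$. Put an arc from $(y,B)$ to $(y',B')$ when $y'\in B$ and $B'\subseteq N^+(y)$. Then $D\to H_2$ if and only if $D^{(2)}\to H_1$. In one direction, take first coordinates. In the other, let $B$ be the set of images of the out-neighbours in $D$.

Our target is the categorical product $H_3=H_2\times K_2$, with $K_2$ regarded as a symmetric digraph. Thus $D\to H_3$ if and only if $D$ is bipartite and $D^{(2)}\to H_1$.

Suppose $D$ has no induced $S$. If $D$ is not bipartite or has a directed 2-cycle, then $D\not\to H_3$, since $H_1$ is loopless. Otherwise $D$ has out-degree at most 2, so $D^{(2)}$ is loopless with out-degree at most 4. The question therefore reduces to $H$-colouring a graph of maximum degree at most 4.

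Conversely, let $G$ have maximum degree at most 4. Build $D$ from the vertex set of $G$ by giving each $v$ two new out-neighbours $v^1,v^2$. Add an arc to each $G$-neighbour of $v$ from one of $v^1,v^2$, using each of them at most twice. Then $D$ is bipartite and has no subgraph $S$. Moreover, $D^{(2)}$ contains $G$ as a symmetric digraph, and maps to $G$ by $v,v^1,v^2\mapsto v$. Hence $D\to H_3$ if and only if $G\to H$. ∎
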